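# A short proof of the Faure–Tsujii theorem on the semiclassical zeta function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Faure and Tsujii proved that, to the right of the line $\operatorname{Re}s=-\chi_0$, the zeros of the semiclassical zeta function of a contact Anosov flow concentrate on the imaginary axis and obey a weak Weyl law. We give a short, self-contained proof. It uses a Poincaré section, a trace class cocycle and an explicit parametrix, and it needs only continuity of the stable and unstable bundles. It also gives the Weyl law with the exact constant, in windows of any fixed length.

## 1. Introduction

Let $f^t$ be a $C^\infty$ contact Anosov flow on a closed manifold $M$ of dimension $2d+1$. Normalize the invariant contact form $\alpha$ to equal $1$ on the generator, and let $\mathrm{Vol}(M)$ be the volume for $\alpha\wedge(d\alpha)^d/d!$. Fix $\chi_0>0$ such that
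$$\|Df^t|_{E_s}\|+\|Df^{-t}|_{E_u}\|\le Ce^{-\chi_0t}\qquad(t\ge0).$$
The semiclassical (Gutzwiller–Voros) zeta function is
$$Z_{sc}(s)=\exp\Big(-\sum_\gamma\sum_{m\ge1}\frac{e^{-sm|\gamma|}}{m\,|\det(1-D_\gamma^m)|^{1/2}}\Big).$$
Here $\gamma$ runs over the prime periodic orbits, $|\gamma|$ is the period, and $D_\gamma$ is the linearized Poincaré map. It is classical that the series converges absolutely for $\operatorname{Re}s>s_0$, where $s_0$ is the pressure of $-\frac12$ times the logarithmic unstable Jacobian.

**Theorem.**

(a) *$Z_{sc}$ extends meromorphically to $\mathbb C$.*

(b) *For every $\tau>0$, the half-plane $\operatorname{Re}s\ge-\chi_0+\tau$ contains only finitely many poles, and only finitely many zeros with $|\operatorname{Re}s|\ge\tau$.*

(c) *Let $0<\tau<\chi_0$ and $H_0>0$. As $|\omega|\to\infty$, uniformly in $H\ge H_0$, the number of zeros with $|\operatorname{Re}s|<\tau$ and $\omega\le\operatorname{Im}s\le\omega+H$, counted with multiplicity, is*
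$$(1+o(1))\,\frac{\mathrm{Vol}(M)}{(2\pi)^{d+1}}\int_\omega^{\omega+H}|y|^d\,dy .$$

### Previous results

The main theorem of Faure and Tsujii [FT1] consists of (a), (b), and the statement that for $H=|\omega|^\delta$ the number in (c) lies between $C^{-1}|\omega|^{d+\delta}$ and $C|\omega|^{d+\delta}$, with $C$ independent of $\tau$. This statement follows from (c). (Its upper bound must be read with $0<\delta\le1$, as (c) shows.) In the remark after their theorem they expect an exact asymptotic and shorter windows, but leave both open.

That paper has 148 pages and contains the only proof of the full theorem that I know. The following related results are known.

- Part (a) also follows from [DG] or [T2].
- The right-hand spectral gap for Ruelle resonances is proved in [T1, NZ], and sharp upper bounds on their number in [DDZ].
- Band structure and Weyl laws for smooth bundles are proved in [FT2], which refers to [FT1] for the non-smooth bundle needed here.
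- Cekić and Guillarmou [CG] give a short proof of gaps around the first band, in dimension three, for smooth potentials and without counting.

### What is new

The proof is new, and so, to my knowledge, is the sharp form (c). There are three simplifications.

1. A smooth stopping rule reduces the flow exactly to a Poincaré section (§2). The frequency $\operatorname{Im}s$ becomes a parameter, so no semigroup or frequency decomposition along the flow is needed.
2. The non-smooth weight is the trace of a smooth cocycle acting on holomorphic functions (§3). This removes all microlocal analysis in the Grassmannian variables, together with the singular charts and Hölder exponents of [FT1].
3. One explicit parametrix, formula (7.1), gives both zero-free regions and the asymptotics of the logarithmic derivative in them. The Weyl law follows. Only times independent of the frequency occur.

Several ideas are borrowed. The Grassmannian extension is due to Cvitanović and Vattay [CV] and is used in [FT1]. Traces on holomorphic forms go back to Ruelle [R]. The splitting into a triangular part and a trace class part is due to Baladi and Tsujii [BT]. The linear model is that of [F, FT1]. The wave packet frame is of the type in [DGM], and a semiclassical reduction to sections appears in [NSZ]. We prove everything we need about these constructions.

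Besides Darboux's theorem, the Sobolev embedding and Schur's test, we use two textbook facts.

- *Fredholm determinants* [S, Ch. 3]. For trace class $X$, $\det(1-X)$ is holomorphic in $X$, is bounded by $e^{\|X\|_{\rm tr}}$, and vanishes exactly when $1-X$ is not invertible. Its logarithmic derivative is $-\operatorname{tr}(X'(1-X)^{-1})$.
- *Subharmonic compactness* [H, Thm. 4.1.9]. A sequence of subharmonic functions on a domain, locally uniformly bounded above, either tends locally uniformly to $-\infty$ or has a subsequence converging in $L^1_{\rm loc}$.

We write $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$ and $G_*u=u\circ G^{-1}$.

## 2. A smooth return map

On $\mathbb R^{2d}\ni(q,p)$ put $\Omega=dq\wedge dp$ and $\theta=\frac12(q\,dp-p\,dq)$. Then $\theta_x(v)=\frac12\Omega(x,v)$, so linear symplectic maps preserve $\theta$.

Choose finitely many disjoint closed discs transverse to the flow, with union $\Sigma$, and a function $\sigma\in C_c^\infty(\operatorname{int}\Sigma;[0,1])$, such that:

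- each disc is a ball in its own copy of $\mathbb R^{2d}$, and $\alpha|_\Sigma=\theta$;
- every orbit segment of some fixed length $t_+$ meets $\{\sigma=1\}$.

To construct them, cover $M$ by finitely many Darboux flow boxes and treat their central discs in turn. An orbit segment meets the discs already chosen in a finite set. So the current disc is covered by finitely many small balls which, slid along the flow by suitable distinct small times, miss the discs already chosen. Sliding preserves $\alpha$. We leave margins, so that smaller concentric balls (on which $\sigma=1$) still cover, and slightly larger ones are still disjoint.

Let $t_->0$ be a lower bound for the time between two crossings of the larger discs. Points in different copies of $\mathbb R^{2d}$ are at infinite distance.

An *arrow* is a pair $(x,t)$ with $x,f^tx\in\Sigma$. It continues to nearby points as a *branch*: a smooth time $t(\cdot)$ and a Poincaré map $F$ between the larger discs. This defines smooth functions of arrows. For bounded $|t|$, branches are defined on balls of uniform size and have uniform bounds. Since the flow preserves $\alpha$,
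$$F^*\theta=\theta+dt. \tag{2.1}$$
In particular $D_{x,t}=dF(x)$ is symplectic.

Projection along the flow splits $T_x\Sigma$ into Lagrangian subspaces $E_u\oplus E_s$. Choose a continuous frame of $E_u$ over $\Sigma$, orthonormal for $|v|^2=\int_0^\infty e^{\chi_0t}\|Df^{-t}v\|^2dt$, and complete it by the dual frame of $E_s$. This gives symplectic matrices $S_x$, continuous in $x$, with
$$S_{f^tx}^{-1}D_{x,t}S_x=A\oplus A^{-T},\qquad A=A_{x,t}.$$
Put $\lambda=e^{\chi_0t_-/4}>1$. Then
$$\|A_{x,t}^{-1}\|\le\min(\lambda^{-2},Ce^{-\chi_0t})\qquad(t>0). \tag{2.2}$$

Now imagine stopping at each crossing with probability $\sigma^2$. Extend $\sigma$ by zero to $M$ and put
$$K(x,t)=1_{t>0}\,\sigma(x)\sigma(f^tx)\prod_{0<t'<t}\big(1-\sigma(f^{t'}x)^2\big).$$
This is a smooth, compactly supported function of arrows, and it vanishes for $t>t_+$.

Along an orbit, let $x_i$ ($i\in\mathbb Z$) be the successive crossings, at times $t_i$. Write $\sigma_i=\sigma(x_i)$ and $K_{il}=K(x_l,t_i-t_l)$. Telescoping gives
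$$K_{i0}+\sum_{0<l<i}K_{il}\sigma_l\sigma_0=\sigma_i\sigma_0\quad(i>0),\qquad\quad \sum_{l<i}K_{il}\sigma_l=\sigma_i. \tag{2.3}$$
Define a smooth function on $\Sigma$ by $\varrho(x_i)=\sum_{l<i}(t_i-t_l)\sigma_iK_{il}\sigma_l$.

**Lemma 1.** *We have $\int_\Sigma\varrho\,dx=\mathrm{Vol}(M)$ and $\sum_{x\in\gamma\cap\Sigma}\varrho(x)=|\gamma|$. If $x_i=x_0$ and $i>0$, then*
$$\sum_{n\ge0}\sum_l(t_i-t_l)K_{il}(K^n)_{l0}=\varrho(x_0). \tag{2.4}$$

*Proof.* For each $n$, the sum $\sum_{l\le n<i}\sigma_iK_{il}\sigma_l$ is a product of two telescoping sums and equals $1$. So the segments $f^{[0,t)}x$, weighted by $\sigma(f^tx)K(x,t)\sigma(x)$, cover each point of $M$ with total weight $1$. Integrating over $M$ and over $\gamma$ gives the first two claims.

By (2.3), $\sum_{n\ge1}(K^n)_{l0}=\sigma_l\sigma_0$ for $l>0$. If $x_i=x_0$, one of $\sigma_0,\dots,\sigma_{i-1}$ equals $1$. Hence $K_{il}=0$ for $l<0$, and $K_{i0}=\sigma_0^2K_{i0}$. This gives (2.4). ∎

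## 3. The weight as a smooth cocycle

**Lemma 2.** *For each $0\le k\le d+d^2$ there are a Hilbert space $\mathcal B$, a trace class operator $\iota$ on it, and bounded operators $g_{x,t}$ (for $t\ge0$) and $g^0_{x,t}$ (for all arrows) with the following properties.*

1. *$g_{x,0}=1$. For $t>0$, $g=\iota\tilde g$, where $\tilde g$ is smooth in operator norm.*
2. *$g_{f^tx,t'}\,g_{x,t}=g_{x,t+t'}$ and $g_{f^tx,t'}\,g^0_{x,t}=g^0_{x,t+t'}$ whenever the left sides are defined.*
3. *$\|g^0_{x,t}\|\le C|\det A_{x,t}|^{1/2}$, and $\|g_{x,t}-g^0_{x,t}\|\le Ce^{-\chi_0t}|\det A_{x,t}|^{1/2}$ for $t\ge0$.*
4. *If $k\ge1$, then $g^0=0$. If $k=0$, then $g^0_{x,0}$ has rank one and trace $1$.*
5. *If $f^tx=x$ and $t>0$, then $\operatorname{tr}g_{x,t}$ is real, depends only on $t$ and the orbit, and is $O(|\det(1-D_{x,t})|^{1/2})$. Moreover $\sum_k(-1)^k\operatorname{tr}g_{x,t}=|\det(1-D_{x,t})|^{1/2}$.*

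*Proof.* Let $\mathbb D_\rho=\{Y\in\mathbb C^{d\times d}:\|Y\|<\rho\}$, and think of $Y$ as the plane $q=Yp$. Let $\mathcal B_\rho$ be the space of square integrable holomorphic functions on $\mathbb D_\rho$ with values in $\Lambda^k(\mathbb C^d\oplus(\mathbb C^{d\times d})^*)$. It is the orthogonal sum of the spaces of homogeneous polynomials. Put $\mathcal B=\mathcal B_1$ and $\iota\phi(Y)=\phi(Y/\lambda)$. This operator equals $\lambda^{-n}$ in degree $n$, so it is of trace class.

For a real matrix $G$ with $G^{-1}=\begin{pmatrix}a&b\\c&e\end{pmatrix}$, set
$$J(Y)=cY+e,\qquad \Phi(Y)=(aY+b)J(Y)^{-1},\qquad \mathsf N(Y)=J(Y)^{-1}\oplus\Phi'(Y)^T,$$
$$\mathcal R(G)\phi(Y)=(\pm\det J(Y))^{1/2}\,\Lambda^k\mathsf N(Y)\,\phi(\Phi(Y)).$$
We use this on balls where $J$ is invertible, choosing the sign and the root so that the scalar factor is positive for real $Y$. The chain rule gives $\mathcal R(G)\mathcal R(G')=\mathcal R(GG')$ wherever the left side is defined.

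For $G=A\oplus A^{-T}$ we have $J=A^T$ and $\Phi(Y)=A^{-1}YA^{-T}$, and $\mathsf N$ is constant with $\|\mathsf N\|\le C\|A^{-1}\|$ if $\|A^{-1}\|\le1$. Let $E\phi$ be the constant function $\phi(0)$ if $k=0$, and let $E=0$ if $k\ge1$. When $\|A^{-1}\|\le\lambda^{-2}$, Cauchy's estimates give
$$\big\|\mathcal R(A\oplus A^{-T})-|\det A|^{1/2}E\big\|_{\mathcal B_{1/\lambda}\to\mathcal B_{\lambda^2}}\le C\|A^{-1}\|\,|\det A|^{1/2}. \tag{3.1}$$

Choose smooth matrices $\tilde S_x$ close to $S_x$, and put $P_x=\tilde S_x^{-1}S_x$. If they are close enough, the maps $\Phi$ of $P_x^{\pm1}$ send $\mathbb D_\rho$ into a fixed compact subset of $\mathbb D_{\lambda\rho}$ for $\rho=\lambda^{-1},1,\lambda$. Then $\mathcal R(P_x^{\pm1}):\mathcal B_{\lambda\rho}\to\mathcal B_\rho$ is uniformly bounded. With $x'=f^tx$, define
$$g_{x,t}=\mathcal R(\tilde S_{x'}^{-1}D_{x,t}\tilde S_x),\qquad g^0_{x,t}=|\det A_{x,t}|^{1/2}\,\mathcal R(P_{x'})\,E\,\mathcal R(P_x^{-1}).$$
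For $t>0$ we have $g_{x,t}=\mathcal R(P_{x'})\mathcal R(A\oplus A^{-T})\mathcal R(P_x^{-1})$, so its map $\Phi$ sends $\mathbb D_\lambda$ into a compact subset of $\mathbb D_1$. The matrix defining $g$ is smooth, so $\tilde g\phi(Y)=(g\phi)(\lambda Y)$ is smooth in operator norm. This proves 1. Properties 2–4 follow from the composition law, (3.1) and (2.2).

Let $x'=x$ and $t>0$. By cyclicity, $\operatorname{tr}g_{x,t}$ is the trace of $\mathcal R(A\oplus A^{-T})$ on $\mathcal B_{1/\lambda}$. Summing over homogeneous polynomials gives
$$\operatorname{tr}g_{x,t}=|\det A|^{1/2}\,\frac{\operatorname{tr}\Lambda^k\mathsf N}{\det(1-\Phi')}.$$
Since $\sum_k(-1)^k\operatorname{tr}\Lambda^k\mathsf N=\det(1-A^{-T})\det(1-\Phi')$, the alternating sum is
$$|\det A|^{1/2}\det(1-A^{-T})=|\det(1-D_{x,t})|^{1/2}.$$
By (2.2), $\det(1-A^{-T})$ and $\det(1-\Phi')$ lie between positive constants. This proves 5. ∎

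For $\operatorname{Re}s>s_0$, choosing any $x\in\gamma\cap\Sigma$, we may therefore define
$$Z_k(s)=\exp\Big(-\sum_{\gamma,m}\frac{e^{-sm|\gamma|}\operatorname{tr}g_{x,m|\gamma|}}{m\,|\det(1-D_\gamma^m)|}\Big).$$
These functions satisfy
$$Z_{sc}=\prod_kZ_k^{(-1)^k},\qquad Z_k(\bar s)=\overline{Z_k(s)}. \tag{3.2}$$
We fix $k$ until §8.

## 4. Transfer operators and determinants

Let $h>0$ be small, $\omega=h^{-2}$ and $s=i\omega+z$. An *amplitude* is a smooth $\mathcal L(\mathcal B)$-valued function $a$ of arrows, supported in $\operatorname{supp}K$. It acts on $\mathcal B$-valued functions by
$$L_au(x')=\sum_{(x,t):\,f^tx=x'}e^{-i\omega t}a(x,t)u(x).$$
Branches preserve volume, so $\|L_a\|_{L^2\to L^2}\le C\sup\|a\|$. Our main amplitude is $a_z=e^{-zt}Kg$.

### Wave packets

Define unitary operators $U_x=U^h_x$ by
$$U_xv(x+hy)=h^{-d}e^{-i\Omega(x,y)/(2h)}v(y).$$
Up to a constant phase, $U_{x+hm}=U_xU^1_m$.

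Given a branch $F$ and points $x,x'$, write $F(x+hy)=x'+hF_h(y)$. The contribution of this branch to $U_{x'}^{-1}L_aU_xv$, evaluated at $F_h(y)$, is
$$e^{i\Psi(y)}a\big(x+hy,t(x+hy)\big)v(y),\qquad\text{where}\quad d\Psi=\theta-F_h^*\theta. \tag{4.1}$$
Indeed $\Psi=-\omega t(x+hy)+(\Omega(x',F_hy)-\Omega(x,y))/(2h)$, and the formula for $d\Psi$ is (2.1). All derivatives of $F_h$ of positive order are bounded uniformly in $h$.

Fix a real $\varphi\in C_c^\infty((-1,1)^{2d})$ with $\sum_{m\in\mathbb Z^{2d}}\varphi(y-m)^2=1$. For $j\in\Sigma_h:=\Sigma\cap h\mathbb Z^{2d}$ and $\zeta\in\mathbb Z^{2d}$ put
$$e_\zeta(y)=(2\pi)^{-d}\varphi(y)e^{i\zeta\cdot y},\qquad (Vu)_{j\zeta}=\langle u,U_je_\zeta\rangle\in\mathcal B.$$
By Parseval's identity, $V^*V$ is multiplication by $\sum_j\varphi((x-j)/h)^2$. This function is at most $1$, and equals $1$ on $\operatorname{supp}\sigma$ for small $h$. So the matrix $\mathbf L_a=VL_aV^*$ satisfies $\mathbf L_aV=VL_a$.

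For an index $(j,\zeta)$ write $S_j^T\zeta=(\xi^q,\xi^p)$, and set
$$W(j,\zeta)=\begin{cases}1+|\xi^q|&\text{if }|\xi^q|\ge|\xi^p|\quad(\text{type }q),\\ (1+|\xi^p|)^{-1}&\text{otherwise}\quad(\text{type }p).\end{cases}$$
Let $w(j,\zeta)$ be the largest integer power of $\lambda$ not exceeding $W(j,\zeta)$. Let $\mathcal H_r$ be the space of $\mathcal B$-valued sequences with $\sum w^{2r}\|c_{j\zeta}\|^2<\infty$.

Split $\mathbf L_a=\mathbf B_a+\mathbf C_a$, where $\mathbf B_a$ consists of the entries from $(j,\zeta)$ to $(j',\zeta')$ with $w(j',\zeta')<w(j,\zeta)$.

**Lemma 3.** *There is $h_0>0$ such that, uniformly in $h\le h_0$, for all $r>0$ and $N\in\mathbb N$,*
$$\|\mathbf B_a\|_{\mathcal H_r\to\mathcal H_r}\le\frac{C\sup\|a\|}{\lambda^r-1},\qquad \|(\mathbf C_a)_{j'\zeta',j\zeta}\|\le\frac{C_N\|a\|_{C^N}}{(1+|\zeta|+|\zeta'|)^N}.$$
*Each $j$ is linked by nonzero entries to a bounded number of $j'$, and conversely. Hence $\mathbf C_a:\mathcal H_r\to\mathcal H_{r'}$ is bounded uniformly in $h$, for all $r,r'$.*

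*Proof.* The part of $\mathbf L_a$ that divides $w$ by exactly $\lambda^n$ is a direct sum of blocks of $\mathbf L_a$. Its norm on $\mathcal H_r$ is at most $\lambda^{-rn}\|L_a\|_{L^2\to L^2}$. Sum over $n\ge1$ to get the first bound.

An entry vanishes unless some $(x,t)\in\operatorname{supp}K$ has $|x-j|_\infty\le h$ and $|f^tx-j'|_\infty\le h$. This bounds the number of links. We claim that, for such an arrow and small $h$,
$$w(j',\zeta')\ge w(j,\zeta)\quad\Longrightarrow\quad 1+|\zeta-D_{x,t}^T\zeta'|\ge c\,(|\zeta|+|\zeta'|). \tag{4.2}$$
Otherwise take counterexamples with $h,c\to0$, so that $|\zeta|+|\zeta'|\to\infty$. We may assume that the two types are constant, that the arrows converge, and that $(S_j^T\zeta,S_{j'}^T\zeta')/(|\zeta|+|\zeta'|)\to(\xi,\xi')$. Then $\xi,\xi'\ne0$, $\xi'^q=A^{-T}\xi^q$ and $\xi^p=A^{-1}\xi'^p$.

By (2.2), a passage from type $p$ to type $q$ is impossible. In the other three cases, $W(j',\zeta')/W(j,\zeta)$ has a limit that is at most $\lambda^{-2}$. But the hypothesis makes this ratio exceed $\lambda^{-1}$. This proves (4.2).

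By (4.1), each entry is a sum of boundedly many integrals $\int e^{i(\zeta\cdot y-\zeta'\cdot F_hy)}b(y)\,dy$, with $b$ supported in $(-1,1)^{2d}$ and $\|b\|_{C^N}\le C_N\|a\|_{C^N}$. The gradient of the phase is controlled by (4.2), and its higher derivatives are $O(|\zeta'|)$. Integration by parts gives the second bound. Schur's test gives the last claim. ∎

### The determinant

Write $L,\mathbf L,\mathbf B,\mathbf C$ for the operators with amplitude $a_z$, and use primes for their $z$-derivatives. Fix a half-strip $\mathcal Z=\{\operatorname{Re}z>-c_1,\ |\operatorname{Im}z|<c_1\}$. Choose an integer $r>2d+1$ so large that $\|\mathbf B\|\le\frac12$ on $\mathcal H_{r'}$ for all $z\in\mathcal Z$ and $r'\ge r-2d-1$. We work on $\mathcal H_r$.

**Proposition 4.** *$Z_k$ is entire. For $h\le h_0$ and $z\in\mathcal Z$ we have $\log|Z_k(i\omega+z)|\le C\omega^d$. If $1-\mathbf L$ is onto, then it is invertible, $Z_k(i\omega+z)\neq0$, and the diagonal entries $X_{j\zeta}$ of $\mathbf L'(1-\mathbf L)^{-1}$ satisfy*
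$$\frac{Z_k'}{Z_k}(i\omega+z)=-\sum_{j,\zeta}\operatorname{tr}X_{j\zeta},\qquad |\operatorname{tr}X_{j\zeta}|\le C\|(1-\mathbf L)^{-1}\|\,\langle\zeta\rangle^{-2d-1}. \tag{4.3}$$

*Proof.* Since $g=\iota\tilde g$ and $\#\Sigma_h=O(\omega^d)$, Lemma 3 gives $\|\mathbf C\|_{\rm tr}\le C\omega^d$. So
$$\mathcal D(z)=\det\big(1-(1-\mathbf B)^{-1}\mathbf C\big)$$
is holomorphic on $\mathcal Z$, with $\log|\mathcal D|\le C\omega^d$. The operator $1-\mathbf L=(1-\mathbf B)-\mathbf C$ is Fredholm of index zero, and it is invertible exactly when $\mathcal D\ne0$.

In that case put $\mathbf Q=\mathbf C'+\mathbf B'(1-\mathbf B)^{-1}\mathbf C$. Then
$$\mathcal D'/\mathcal D=-\operatorname{tr}\mathbf Q(1-\mathbf L)^{-1},\qquad \mathbf Q(1-\mathbf L)^{-1}=\mathbf L'(1-\mathbf L)^{-1}-\mathbf B'(1-\mathbf B)^{-1}.$$
The last term strictly lowers $w$, so its diagonal is zero. Also $\mathbf Q$ is $\iota$ times an operator that is uniformly bounded from $\mathcal H_r$ to both spaces $\mathcal H_{r\pm(2d+1)}$. Since $\min(w,w^{-1})\le C\langle\zeta\rangle^{-1}$, we obtain (4.3) with $\mathcal D$ in place of $Z_k$.

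It remains to identify $\mathcal D$. As $\operatorname{Re}z\to+\infty$ we have $\|\mathbf L\|\to0$ and $\mathcal D\to1$. For large $\operatorname{Re}z$,
$$\mathbf Q(1-\mathbf L)^{-1}=\sum_{n\ge0}(\mathbf L'\mathbf L^n-\mathbf B'\mathbf B^n)$$
converges in trace norm. The trace of the $n$th term is the absolutely convergent sum of the traces of the diagonal entries of $VL'L^nV^*$.

By a partition of unity, $L'L^n$ is a finite sum of operators $u\mapsto(bu)\circ F^{-1}$, with $b$ smooth and compactly supported. Put $\varphi_j=h^dU_j\varphi$. The diagonal entry of such an operator has trace
$$(2\pi h)^{-2d}\int\operatorname{tr}b(x)\,\varphi_j(x)\overline{\varphi_j(Fx)}\,e^{i\zeta\cdot(x-Fx)/h}\,dx .$$
Insert $e^{-\delta|\zeta|^2}$, apply Poisson summation in $\zeta$, and let $\delta\to0$. On the support $|x-Fx|_\infty<2h$, and fixed points are nondegenerate. So the sum over $j$ and $\zeta$ is $\sum_{Fx=x}\operatorname{tr}b(x)/|\det(1-dF(x))|$.

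Summing over $n$ by (2.4), whose terms are nonnegative, and using Lemma 1, we get
$$\frac{\mathcal D'}{\mathcal D}(z)=\sum_{f^tx=x,\ t>0}\frac{\varrho(x)\,e^{-st}\operatorname{tr}g_{x,t}}{|\det(1-D_{x,t})|}=\frac{Z_k'}{Z_k}(s).$$
Both functions tend to $1$ as $\operatorname{Re}z\to+\infty$, so $\mathcal D(z)=Z_k(i\omega+z)$. Fixing $h$ and letting $c_1\to\infty$ shows that $Z_k$ is entire. ∎

## 5. The linear model

On the Schwartz space $\mathcal S(\mathbb R^{2d})$ put $\nabla_v=\partial_v+\frac i2\Omega(y,v)$. These operators are skew-symmetric and commute with every $U^1_m$. For symplectic $G$,
$$\nabla_{Gv}G_*=G_*\nabla_v,\qquad U^1_{Gm}G_*=G_*U^1_m .$$
Let $\|u\|_{(N)}$ be the sum of the $L^2$ norms of all products of at most $N$ coordinate operators $\nabla$ applied to $u$. The operators $(S_x)_*^{\pm1}$ are uniformly bounded in these norms.

The transform
$$\hat u(\eta,\mu)=(2\pi)^{-d/2}\int e^{i(\eta-\mu)\cdot p/2}\,u(\eta+\mu,p)\,dp$$
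is unitary and preserves $\mathcal S$. It turns $\nabla_q$ into $\partial_\mu$ and $\nabla_p$ into $i\mu$. For $m=(a,b)$ and $G=A\oplus A^{-T}$, changes of variables give
$$\widehat{U^1_mu}=e^{ib\cdot(\eta-a/2)}\hat u(\eta-a,\mu),\qquad \widehat{G_*u}=|\det A|^{-1}\hat u(A^{-1}\eta,A^{-1}\mu).$$
Thus $|\det A|^{1/2}G_*$ is unitary in $\eta$, and in $\mu$ it flattens a function towards its value at $0$. This suggests the definition
$$\widehat{\Pi^\epsilon u}(\eta,\mu)=\hat u(\eta,\epsilon\mu),\qquad \Pi_x^\epsilon=(S_x)_*\Pi^\epsilon(S_x)_*^{-1}\qquad(0\le\epsilon\le1).$$
These operators commute with $U^1_m$, and they preserve $\mathcal S$ when $\epsilon>0$.

By Fourier inversion, $\Pi^0$ has the smooth kernel $(2\pi)^{-d}e^{i(q'\cdot p'+q\cdot p-2q\cdot p')/2}$, which equals $(2\pi)^{-d}$ on the diagonal. Since $\int\varphi^2=1$, dominated convergence and Fourier series give, uniformly in $x$,
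$$\lim_{\epsilon\to0}\langle\Pi_x^\epsilon e_\zeta,e_\zeta\rangle=\langle\Pi^0_xe_\zeta,e_\zeta\rangle,\qquad \sum_\zeta\langle\Pi_x^0e_\zeta,e_\zeta\rangle=(2\pi)^{-d}. \tag{5.1}$$

For $0<\epsilon\le1$ and an arrow $(x,t)$, we consider two cases:

- **(I)** $Q_x=\Pi_x^\epsilon$ and $\epsilon\|A_{x,t}^{-1}\|\le1$. Here $t$ has either sign, and we put $\kappa(t)=1$.
- **(II)** $Q_x=1-\Pi^\epsilon_x$ and $t>0$. We put $\kappa(t)=e^{-\chi_0t}$.

**Lemma 5.** *In either case, let $u\in\mathcal S$ and $\psi=|\det A_{x,t}|^{1/2}(D_{x,t})_*Q_xu$. Let $\Lambda$ be any translate of $\mathbb Z^{2d}$, and write $S_{f^tx}^T\zeta=(\xi^q,\xi^p)$. Then*
$$\Big(\sum_{m\in\Lambda}|\langle\psi,U^1_me_\zeta\rangle|^2\Big)^{1/2}\le C_N\,\kappa(t)\,\langle\zeta\rangle^{d+1}\langle\xi^q\rangle^{-N}\|u\|_{(N+d+1)},$$
*with $C_N$ independent of $x,t,\epsilon,\zeta$ and $\Lambda$.*

*Proof.* Put $u_0=(S_x)_*^{-1}u$, $\psi_0=(S_{f^tx})_*^{-1}\psi$, and
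$$b(\eta)=|\det A|^{-1/2}\max_{|\beta|\le N+1}\ \sup_\mu|\partial_\mu^\beta\hat u_0(A^{-1}\eta,\mu)|.$$
The Sobolev embedding in $\mu$ gives $\|b\|_{L^2}\le C\|u\|_{(N+d+1)}$. In the two cases, $|\det A|^{1/2}\hat\psi_0$ equals respectively
$$\hat u_0(A^{-1}\eta,\epsilon A^{-1}\mu)\qquad\text{and}\qquad \hat u_0(A^{-1}\eta,A^{-1}\mu)-\hat u_0(A^{-1}\eta,\epsilon A^{-1}\mu).$$
The chain rule, the mean value theorem and (2.2) give $|\partial_\mu^\beta\hat\psi_0|\le C\kappa\,b(\eta)\langle\mu\rangle$ for $|\beta|\le N$.

Let $v_1,\dots,v_d$ be the first $d$ columns of $S_{f^tx}$. Since $\langle\mu\rangle^{-d}\in L^2(\mathbb R^d)$, the Cauchy–Schwarz inequality yields
$$|\langle\psi,\nabla_{v_i}^l\phi\rangle|\le C\kappa\,\|u\|_{(N+d+1)}\|\phi\|_{(d+1)}\qquad(l\le N,\ \phi\in\mathcal S). \tag{5.2}$$

Now $\xi^q_i=\zeta\cdot v_i$. Iterating the identity $i(\zeta\cdot v)\varphi e^{i\zeta\cdot y}=\nabla_v(\varphi e^{i\zeta\cdot y})-(\nabla_v\varphi)e^{i\zeta\cdot y}$ gives
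$$(\xi^q_i)^Ne_\zeta=\sum_{l\le N}\nabla_{v_i}^l(\varphi_le^{i\zeta\cdot y}),$$
where the $\varphi_l$ are independent of $\zeta$ and bounded in $C_c^\infty((-1,1)^{2d})$. By bounded overlap of supports, $\phi=\sum_mc_mU^1_m(\varphi_le^{i\zeta\cdot y})$ satisfies $\|\phi\|_{(d+1)}\le C\langle\zeta\rangle^{d+1}\|c\|_{\ell^2}$. Insert this in (5.2) and take the supremum over finitely supported $c$ of norm $1$. This proves the lemma when $|\xi^q|\ge1$. The same argument with $N=0$ covers $|\xi^q|<1$. ∎

## 6. From the model to the flow

A *profile* is a family $\psi_{x,t}$ of $\mathcal L(\mathcal B)$-valued Schwartz functions, indexed by arrows, that is bounded in the Schwartz topology and vanishes for large $|t|$. No continuity in $(x,t)$ is required. Profiles and amplitudes may depend on $h$, provided their bounds and time ranges do not. Define $\operatorname{Op}(\psi):\ell^2(\Sigma_h;\mathcal B)\to\mathcal H_r$ by
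$$\operatorname{Op}(\psi)c=V\sum_{j\in\Sigma_h}\ \sum_{t:\,f^tj\in\Sigma}e^{-i\omega t}\,U_{f^tj}\psi_{j,t}\,c_j .$$

Integration by parts gives, for a Schwartz seminorm $p_N$,
$$\|\langle U_xv,U_{j'}e_{\zeta'}\rangle\|\le p_N(v)\,\langle(j'-x)/h\rangle^{-N}\langle\zeta'\rangle^{-N}. \tag{6.1}$$
For bounded $|t|$, a ball of radius $h$ contains $f^tj$ for only a bounded number of pairs $(j,t)$. So by Schur's test, $\|\operatorname{Op}(\psi)\|$ is bounded by a Schwartz seminorm of $\psi$, uniformly in $h$.

**Lemma 6.** *As $h\to0$, we have $\mathbf L_a\operatorname{Op}(\psi)=\operatorname{Op}(a*\psi)+o(1)$ in norm, where*
$$(a*\psi)_{x,t}=\sum_{t'}a(f^{t'}x,t-t')\,(D_{f^{t'}x,\,t-t'})_*\psi_{x,t'}.$$

*Proof.* By Lemma 3 and the preceding bound, both sides are continuous in $\psi$, uniformly in $h$. So we may assume that all $\psi_{x,t}$ are supported in a fixed ball.

Use $\mathbf L_aV=VL_a$, and apply (4.1) with $x'=F(x)$. On a fixed ball $F_h\to D_{x,t}$ in $C^\infty$, and $D_{x,t}$ preserves $\theta$. Hence $\Psi+\omega t\to0$ in $C^\infty$, and
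$$L_aU_xv=\sum_te^{-i\omega t}\,U_{f^tx}\big(a(x,t)(D_{x,t})_*v+o(1)\big).$$
The error is small in $\mathcal S$, uniformly in $x$ and for $v$ in bounded subsets of $C_c^\infty$. Apply this to each packet in $\operatorname{Op}(\psi)$. The errors form a profile whose seminorms tend to zero. ∎

The point of the next lemma is that its constant does not depend on the time.

**Lemma 7.** *Fix $\epsilon$, $\zeta$ and an interval $I$ of length at most $t_-/2$. Suppose that one of the cases* (I), (II) *holds for all arrows with $t\in I$. Let*
$$\psi_{x,t}=1_I(t)\,\big((D_{x,t})_*Q_xe_\zeta\big)\,\Theta_{x,t},\qquad \|\Theta_{x,t}\|_{\mathcal L(\mathcal B)}\le|\det A_{x,t}|^{1/2}.$$
*Then, with $n_0=2r+d+1$ and $C$ independent of $\epsilon,\zeta,I,\Theta$,*
$$\limsup_{h\to0}\|\operatorname{Op}(\psi)\|\le C\langle\zeta\rangle^{n_0}\sup_I\kappa .$$

*Proof.* Each $j$ has at most one arrow with $t\in I$. Discard the $j$ that have none. For the others write
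$$Fj=f^tj,\qquad v_j=|\det A_{j,t}|^{1/2}(D_{j,t})_*Q_je_\zeta .$$
Absorb the contraction $e^{-i\omega t}|\det A_{j,t}|^{-1/2}\Theta_{j,t}$ into $c_j$. The remaining operator $c\mapsto V\sum c_jU_{Fj}v_j$ has a scalar matrix, so we may take $\mathcal B=\mathbb C$.

*Localization.* Tile the target by cubes of side $Rh$. For $Fj$ in a cube $\square$, keep only the entries with $j'$ in the tripled cube $3\square$. By (6.1) and Schur's test, the discarded part has norm $O(1/R)$, uniformly in $h$. Each point lies in at most $3^{2d}$ tripled cubes. It therefore suffices to prove the bound for the block belonging to one cube, uniformly over cubes and with $C$ independent of $R$, and then let $R\to\infty$.

*Freezing.* Fix $x\in\Sigma_h$ with $x'=Fx\in\square$, and let $(x,t)$ be its arrow. Since $|I|\le t_-/2$, for small $h$ all arrows with time in $I$ that end in $\square$ lie on the branch through $(x,t)$. So every $j$ with $Fj\in\square$ has the form $j=x+hm$, with $m\in\mathbb Z^{2d}$ bounded independently of $h$. By uniform continuity of $S$,
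$$Fj=x'+h\big(D_{x,t}m+o(1)\big),\qquad v_j=v_x+o(1)\ \text{ in }\mathcal S .$$
The commutation relations of §5 now give
$$\sum_{Fj\in\square}c_jU_{Fj}v_j=U_{x'}\Big(|\det A_{x,t}|^{1/2}(D_{x,t})_*Q_xu+o(1)\|c\|\Big),\qquad u=\sum_m\tilde c_mU^1_me_\zeta,$$
where $|\tilde c_m|=|c_{x+hm}|$. The error is negligible by (6.1), and $\|u\|_{(n_0)}\le C\langle\zeta\rangle^{n_0}\|c\|$ by bounded overlap.

*Summation.* For $j'\in3\square$ we have $S_{j'}=S_{x'}+o(1)$. Checking the two types shows that, for small $h$,
$$w(j',\zeta')\le C\langle\xi^q\rangle^2\langle\zeta'\rangle^{-1},\qquad \xi=S_{x'}^T\zeta'.$$
Lemma 5 with $N=2r$ therefore bounds the squared norm of the main term by
$$C\kappa(t)^2\,\|u\|_{(n_0)}^2\sum_{\zeta'}\langle\zeta'\rangle^{2d+2-2r}.$$
The sum converges because $r>2d+1$. ∎

## 7. The parametrix

**Proposition 8.** *Let $\mathcal K\subset\{\operatorname{Re}z>-\chi_0\}$ be compact. If $k=0$, assume that it misses the imaginary axis. Then $Z_k(i\omega+z)\ne0$ for $z\in\mathcal K$ and all large $\omega$. For $k=0$, uniformly on $\mathcal K$,*
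$$\lim_{\omega\to+\infty}\ \omega^{-d}\,\frac{Z_0'}{Z_0}(i\omega+z)=-1_{\operatorname{Re}z<0}\,\frac{\mathrm{Vol}(M)}{(2\pi)^d}.$$

*Proof.* Choose $\mathcal Z\supset\mathcal K$. We allow $z\in\mathcal K$ to depend on $h$, which gives uniformity. Let $T>t_+$, and let $0<\epsilon\le1$ be so small that $\epsilon\|A_{x,t}^{-1}\|\le1$ for $|t|\le T+t_+$. Constants below are independent of $T$ and $\epsilon$. The symbol $o(1)$ refers to $h\to0$ with $T,\epsilon,\zeta$ fixed.

**Step 1: an exact solution of the model equation.** Let $\delta_\zeta$ be the profile $1_{t=0}\,e_\zeta$. Put $\psi_{x,t}=\sigma(x)\sigma(f^tx)\,b_{x,t}$, where
$$b_{x,t}=e^{-zt}(D_{x,t})_*\Big[1_{t>0}\;e_\zeta\,g_{x,t}-1_{\operatorname{Re}z<0}\;(\Pi_x^\epsilon e_\zeta)\,g^0_{x,t}\Big]. \tag{7.1}$$
Apply the cocycle rules and the two identities (2.3), one to each term. This gives
$$\psi=a_z*(\delta_\zeta+\psi).$$
Now truncate: $\psi^T=1_{|t|\le T}\,\psi$. The same identities show that
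$$\psi^T-a_z*(\delta_\zeta+\psi^T)=\vartheta\,b, \tag{7.2}$$
where the $\vartheta_{x,t}$ are scalars of modulus at most $1$, supported in $T-t_+\le|t|\le T+t_+$.

**Step 2: decay in both time directions.** For $t>0$ write
$$e_\zeta\,g=(\Pi_x^\epsilon e_\zeta)g^0+(\Pi_x^\epsilon e_\zeta)(g-g^0)+\big((1-\Pi_x^\epsilon)e_\zeta\big)g .$$
Multiply $b$ by scalars of modulus at most $1$, and restrict it to an interval of length $t_-/2$ near a time $t$, within $[-T-t_+,T+t_+]$. We estimate $\limsup\|\operatorname{Op}(\cdot)\|$ by Lemmas 2 and 7.

The last two terms contribute at most $C\langle\zeta\rangle^{n_0}e^{-(\operatorname{Re}z+\chi_0)t}$. The term $(\Pi_x^\epsilon e_\zeta)g^0$ contributes at most $C\langle\zeta\rangle^{n_0}e^{-t\operatorname{Re}z}$, and it survives in (7.1) only if $k=0$ and $t\operatorname{Re}z\ge0$. So the total is at most $C\langle\zeta\rangle^{n_0}e^{-\nu|t|}$, for some $\nu=\nu(\mathcal K)>0$.

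Let $I_\zeta:\ell^2(\Sigma_h;\mathcal B)\to\mathcal H_r$ place a sequence at frequency $\zeta$. Since $\operatorname{Op}(\delta_\zeta)=VV^*I_\zeta$, we have $\mathbf L_aI_\zeta=\mathbf L_a\operatorname{Op}(\delta_\zeta)$. Put $G_\zeta=I_\zeta+\operatorname{Op}(\psi^T)$. Summing over intervals, and using Lemma 6 and (7.2), we obtain
$$\|G_\zeta\|\le C\langle\zeta\rangle^{n_0}+o(1),\qquad \|(1-\mathbf L)G_\zeta-I_\zeta\|\le C\langle\zeta\rangle^{n_0}e^{-\nu T}+o(1). \tag{7.3}$$

**Step 3: inversion.** Group the rows of $\mathbf C$ by frequency: $\mathbf C=\sum_\zeta I_\zeta\mathbf C_\zeta$. Lemma 3 gives $\|\mathbf C_\zeta\|_{\mathcal H_r\to\ell^2}\le C_N\langle\zeta\rangle^{-N}$. By (7.3),
$$(1-\mathbf L)\Big(1+\sum_{|\zeta|\le T}G_\zeta\mathbf C_\zeta\Big)=1-\mathbf B+O(e^{-\nu T}+T^{-1})+o(1).$$
For large $T$ and then small $h$, the right side is within $3/4$ of the identity. So $1-\mathbf L$ has a uniformly bounded right inverse. By Proposition 4, $Z_k(i\omega+z)\ne0$ and $\|(1-\mathbf L)^{-1}\|\le C$.

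**Step 4: the trace.** Let $k=0$ and fix $\zeta$. By (7.3),
$$(1-\mathbf L)^{-1}I_\zeta=G_\zeta+O_\zeta(e^{-\nu T})+o(1).$$
The amplitude of $\mathbf L'$ is $-ta_z$, which has $\iota$ as a left factor. Apply Lemma 6 to the remaining factor. Multiplication by $\iota$ then makes the error in each entry small in trace norm. With $\phi=(-ta_z)*(\delta_\zeta+\psi^T)$, we get, uniformly in $j$,
$$\operatorname{tr}X_{j\zeta}=\sum_te^{-i\omega t}\big\langle U_{f^tj}\operatorname{tr}\phi_{j,t},\,U_je_\zeta\big\rangle+O_\zeta(e^{-\nu T})+o(1).$$

Only finitely many points of $\Sigma$ are periodic with period at most $T+t_+$. By (6.1), the terms with $t\ne0$ are bounded, and they tend to zero uniformly outside any neighbourhood of these points. So their contribution to $h^{2d}\sum_j\operatorname{tr}X_{j\zeta}$ is $o(1)$.

For $t=0$, formula (7.1) and the definition of $\varrho$ give
$$\phi_{x,0}=1_{\operatorname{Re}z<0}\;\varrho(x)\,(\Pi_x^\epsilon e_\zeta)\,g^0_{x,0},\qquad \operatorname{tr}g^0_{x,0}=1 .$$
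Its contribution is a Riemann sum. Letting $h\to0$, then $\epsilon\to0$, then $T\to\infty$, we find
$$\omega^{-d}\sum_j\operatorname{tr}X_{j\zeta}-1_{\operatorname{Re}z<0}\int_\Sigma\varrho(x)\langle\Pi^0_xe_\zeta,e_\zeta\rangle\,dx\longrightarrow0 .$$
The bound in (4.3) allows us to sum over $\zeta$ by dominated convergence. Formula (5.1) and Lemma 1 give the stated limit. ∎

## 8. Proof of the Theorem

**(a)** This follows from (3.2) and Proposition 4.

**(b)** The entire functions $Z_k$ have no zeros in $\operatorname{Re}s>s_0$, and finitely many in any bounded set. Apply Proposition 8 with $\mathcal K=[-\chi_0+\tau,s_0]$, removing $(-\tau,\tau)$ when $k=0$, and use the symmetry in (3.2). In the half-plane $\operatorname{Re}s\ge-\chi_0+\tau$, each $Z_k$ with $k\ge1$ then has finitely many zeros, and $Z_0$ has finitely many with $|\operatorname{Re}s|\ge\tau$. The product formula in (3.2) gives (b).

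**(c)** By the proof of (b), it suffices to count the zeros of $Z_0$. On $\operatorname{Re}z>-\chi_0$ consider the subharmonic functions
$$u_\omega(z)=\omega^{-d}\log|Z_0(i\omega+z)|,\qquad \omega\to+\infty.$$
They are locally uniformly bounded above by Proposition 4, and they tend to $0$ uniformly on $\operatorname{Re}z\ge s_0+1$. So every sequence $\omega\to+\infty$ has a subsequence along which they converge in $L^1_{\rm loc}$ to some $u$, and $\Delta u\ge0$.

Put $c=(2\pi)^{-d}\mathrm{Vol}(M)$. By Proposition 8, $u=0$ for $\operatorname{Re}z>0$, and $u=c'-c\operatorname{Re}z$ for $\operatorname{Re}z<0$, with $c'$ constant. If $c'\neq0$, then $\Delta u$ would contain a derivative of a delta function and would not be a measure. Hence
$$u_\omega\longrightarrow c\,\max(0,-\operatorname{Re}z)\qquad\text{in }L^1_{\rm loc}.$$

Now $\frac1{2\pi}\Delta u_\omega$ is $\omega^{-d}$ times the counting measure of the zeros of $Z_0(i\omega+\cdot)$. These positive measures therefore converge weakly to $c/2\pi$ times length on the imaginary axis. This proves (c) for each fixed $H>0$, for closed or half-open windows, as $\omega\to+\infty$. Symmetry gives the case $\omega\to-\infty$.

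Finally, let $H\ge H_0$ vary. Cut the window into pieces of a small fixed length $\eta$ and one shorter remainder, and add the counts. The remainder causes a relative error $O(\eta/H_0)$. The pieces in any fixed bounded region contribute $O(1)$, which is negligible. Letting $\eta\to0$ gives the uniformity in $H$. ∎

## References

[BT] V. Baladi, M. Tsujii, *Dynamical determinants and spectrum for hyperbolic diffeomorphisms*, Contemp. Math. 469 (2008).

[CG] M. Cekić, C. Guillarmou, *First band of Ruelle resonances for contact Anosov flows in dimension 3*, Comm. Math. Phys. 386 (2021); arXiv:2011.05959.

[CV] P. Cvitanović, G. Vattay, *Entire Fredholm determinants for evaluation of semiclassical and thermodynamical spectra*, Phys. Rev. Lett. 71 (1993).

[DDZ] K. Datchev, S. Dyatlov, M. Zworski, *Sharp polynomial bounds on the number of Pollicott–Ruelle resonances*, Ergodic Theory Dynam. Systems 34 (2014).

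[DG] S. Dyatlov, C. Guillarmou, *Pollicott–Ruelle resonances for open systems*, Ann. Henri Poincaré 17 (2016).

[DGM] I. Daubechies, A. Grossmann, Y. Meyer, *Painless nonorthogonal expansions*, J. Math. Phys. 27 (1986).

[F] F. Faure, *Prequantum chaos: resonances of the prequantum cat map*, J. Mod. Dyn. 1 (2007).

[FT1] F. Faure, M. Tsujii, *The semiclassical zeta function for geodesic flows on negatively curved manifolds*, Invent. Math. 208 (2017), 851–998; arXiv:1311.4932.

[FT2] F. Faure, M. Tsujii, *Micro-local analysis of contact Anosov flows and band structure of the Ruelle spectrum*, arXiv:2102.11196.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

[NSZ] S. Nonnenmacher, J. Sjöstrand, M. Zworski, *From open quantum systems to open quantum maps*, Comm. Math. Phys. 304 (2011).

[NZ] S. Nonnenmacher, M. Zworski, *Decay of correlations for normally hyperbolic trapping*, Invent. Math. 200 (2015).

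[R] D. Ruelle, *Zeta-functions for expanding maps and Anosov flows*, Invent. Math. 34 (1976).

[S] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., Amer. Math. Soc., 2005.

[T1] M. Tsujii, *Quasi-compactness of transfer operators for contact Anosov flows*, Nonlinearity 23 (2010).

[T2] M. Tsujii, *On cohomological theory of dynamical zeta functions*, arXiv:1805.11992.
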